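# Reflections, spinor structures, and cobordism of hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that closed hyperbolic manifolds which are not boundaries exist in every dimension $n\ge4$; the dimensions $n\equiv3 \bmod 4$ had been left open. The unoriented cobordism ring is generated by hyperbolic manifolds. Orientable examples are constructed for every odd $n$ such that neither $n+1$ nor $n+3$ is a power of two. For every $n\equiv1,2 \bmod 8$ there is a closed hyperbolic spin manifold with non-zero $\alpha$-invariant. All these results follow from one theorem, which replaces certain bundles over flat manifolds by cobordant hyperbolic manifolds. Orientations and spin structures are carried through the construction by twisting them with an auxiliary representation of a group generated by reflections.

**Keywords:** hyperbolic manifolds, cobordism, spinor structures, $\alpha$-invariant

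**Mathematics Subject Classification (2020):** Primary 57R75 and 57K50; Secondary 53C27 and 22E40.

## 1. Introduction

A closed manifold of constant curvature has vanishing rational Pontryagin classes, so whether it bounds is a question about 2-torsion. Every flat manifold bounds, by a theorem of Hamrick and Royster [HR]. The hyperbolic case is harder. In high dimensions the known examples come from arithmetic groups. Torsion is removed from these by passing to finite coverings, and a covering of even degree destroys all Stiefel–Whitney numbers.

Non-zero characteristic *classes* are better understood. Martelli, Riolo and Slavich [MRS] found closed orientable hyperbolic manifolds without spin structures. Further examples arise when the strict hyperbolization of Charney and Davis [CD] is applied to flat manifolds [BRR]. Characteristic *numbers* were reached by Chen [C]. He combined the embedding theorem of Kolpakov, Reid and Slavich [KRS] with cutting and pasting along an involution, and obtained closed hyperbolic manifolds that do not bound for $n\geq4$, $n\not\equiv3\bmod 4$. The purpose of this paper is to settle the remaining dimensions and to treat the corresponding problems for oriented and spin cobordism.

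We use the same two geometric operations as Chen, but perform them equivariantly, adding one reflection with each new dimension. This creates a difficulty for orientations and spin structures: a reflection preserves neither, and commuting reflections lift to anticommuting elements of a pin group. The remedy is taken from Friedrich and Trautman [FT]. They showed that a manifold can carry a spinor bundle without having a pin$^c$ structure, because an auxiliary vector bundle can absorb the obstruction. What has to lift is the sum of the tangent and auxiliary bundles. We apply this idea to group actions, with a representation $E$ as the auxiliary bundle. The reflections then act on the spinors of $TY\oplus E$, and $E$ is discarded only at the last step.

Sections 2 and 3 describe the lattices and the twisted structures. In Section 4 we prove that certain bundles over real Bott manifolds are cobordant to hyperbolic manifolds. Section 5 gives hyperbolic spin manifolds with $\alpha\neq0$; previously, harmonic spinors on a hyperbolic manifold of dimension greater than two had been detected by an equivariant index [RRT]. Section 6 gives manifolds that do not bound in all dimensions $n\ge4$, as well as orientable ones. To our knowledge, neither the orientable examples nor, for $n>2$, those with $\alpha\ne0$ were known. The papers mentioned so far are cited for credit; no proof below depends on them.

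## 2. Notation and preliminaries

Manifolds are smooth and need not be connected or orientable. Cohomology has coefficients in $\mathbb Z_2$. For a real vector bundle, $s_m$ denotes the sum of the $m$th powers of its Stiefel–Whitney roots; this class is additive. By Thom's theorem [T], the unoriented cobordism ring $\mathfrak N_*$ is polynomial, with one generator in each dimension $n$ such that $n+1$ is not a power of two. Any manifolds with $s_n\ne0$ can serve as generators.

For a closed spin manifold with complex Dirac operator $D$, put
$$
\alpha=\dim\ker D \bmod 2\quad (n\equiv1\bmod 8),\qquad \alpha=\tfrac12\dim\ker D \bmod 2\quad (n\equiv2\bmod 8).
$$
This is an additive invariant of spin cobordism [LM, §II.7].

Let $\varphi=(1+\sqrt5)/2$ and
$$
f_n=(1-\varphi)x_0^2+x_1^2+\dots+x_n^2 .
$$
Denote by $\Lambda_n$ the group of matrices over $\mathbb Z[\varphi]$ preserving $f_n$ and the upper sheet $\mathbb H^n$ of its hyperboloid. The Galois conjugate of $f_n$ is definite, so $\Lambda_n$ is a cocompact arithmetic lattice of simplest type. If $\rho$ is the reflection of $\mathbb H^{n+1}$ in $\mathbb H^n$, then $\Lambda_n\times\langle\rho\rangle\subset\Lambda_{n+1}$.

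We need two known facts, both trivial for $n\le1$.

(A) Every convex cocompact subgroup of $\Lambda_n$ is *separable*, that is, an intersection of subgroups of finite index [BHW].

(B) The group $\Lambda_n$ is virtually compact special [BHW, HW]. Therefore its subgroups of finite index are *good*: they have the same cohomology with finite coefficients as their profinite completions [MZ].

Throughout, $\Delta$ denotes a normal subgroup of finite index in $\Lambda_{n+1}$. A statement holds for *small* $\Delta$ if it holds for all $\Delta$ contained in some subgroup of finite index.

**Lemma 1.** *If $\Theta$ is a torsion-free subgroup of finite index in $\Lambda_n\times\langle\rho\rangle$, then $\Delta\Theta$ is torsion-free for small $\Delta$.*

*Proof.* The group $\Theta$ projects isomorphically onto a subgroup of finite index in $\Lambda_n$. It is thus good and of finite cohomological dimension. Its profinite completion $\widehat\Theta$ then has finite cohomological dimension, and so is torsion-free. By (A), all subgroups of finite index in $\Theta$ are separable in $\Lambda_{n+1}$. Hence the closure of $\Theta$ in $\widehat\Lambda_{n+1}$ is $\widehat\Theta$.

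Let $t\ne1$ be an element of finite order in $\Lambda_{n+1}$. Its conjugacy class in $\widehat\Lambda_{n+1}$ is compact and consists of non-trivial elements of finite order. This class is therefore disjoint from $\widehat\Theta$, and the two sets have disjoint images in $\Lambda_{n+1}/\Delta$ for small $\Delta$. Up to conjugacy, there are only finitely many such $t$. $\square$

## 3. Admissible manifolds and twisted structures

From now on, $G$ is a finite elementary abelian 2-group.

### 3.1. Admissible manifolds

**Definition 1.** Let $\Gamma\subset\Lambda_n$ have finite index, and let $\kappa:\Gamma\to G$ be a homomorphism with torsion-free kernel. Put
$$
Y(\Gamma,\kappa)=\Gamma\backslash(G\times\mathbb H^n),\qquad \gamma(g,x)=(\kappa(\gamma)g,\gamma x).
$$
A finite disjoint union of such $G$-manifolds is called *admissible*.

An admissible manifold is closed and hyperbolic, and $G$ acts on it by isometries. An element $g$ has a fixed point in $Y(\Gamma,\kappa)$ if, and only if, $g=\kappa(\gamma)$ for some $\gamma$ of finite order. A point, with $G$ trivial, is admissible.

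The next two examples are small covers in the sense of [DJ]. For $d=2,3$, the reflections in the vectors
$$
e_0-\varphi e_1,\quad e_1-e_2,\ \dots,\ e_{d-1}-e_d,\quad e_d
$$
belong to $\Lambda_d$. They generate the Coxeter groups $[5,4]$ and $[5,3,4]$, respectively. Thus $\Lambda_d$ contains, with finite index, the reflection group $\Gamma$ of the regular right-angled pentagon or dodecahedron.

Colour the facets of this polytope by elements of $G=\mathbb Z_2^d$, so that the colours at each vertex form a basis. This defines $\kappa:\Gamma\to G$ with torsion-free kernel. The group $G$ has one fixed point in $Y(\Gamma,\kappa)$ over each vertex and no others. The *weights* at that point, meaning the characters of $G$ in the tangent space, form the basis dual to the colours.

**Example 1.** Let $g_1,g_2,g_3$ be the non-zero elements of $\mathbb Z_2^2$. Colour the sides of the pentagon by $g_1,g_2,g_1,g_2,g_3$. Write $u,v$ and $w=u+v$ for the non-zero characters. Each of the three pairs of weights
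$$
\{u,v\},\quad\{u,w\},\quad\{v,w\}
$$
occurs an odd number of times.

**Example 2.** Let $G=\mathbb Z_2^3$ be generated by $g_1,\dots,g_4$, with the relation $\sum g_i=0$. Give the top face of the dodecahedron the colour $g_1$ and the bottom face the colour $g_2$. Give the upper ring the colours $g_2,g_3,g_2,g_3,g_4$ and the lower ring the colours $g_4,g_1,g_4,g_1,g_3$. Here the $i$th lower face meets the $i$th and $(i+1)$st upper faces.

Each colour is used three times, so exactly five vertices omit it. Let $u_1,\dots,u_4$ be the coordinates of $\mathbb Z_2^4$. At a vertex omitting $g_i$, the weights are
$$
u_i+u_j,\qquad j\ne i .
$$
The character $\varepsilon=u_1+\dots+u_4$ takes the value 1 on every colour. Thus $\varepsilon\circ\kappa$ is the orientation character of $\Gamma$.

### 3.2. Twisted spinor structures

**Definition 2.** Let $Y$ be a $G$-manifold and $E$ a real representation of $G$. An *$E$-orientation* of $Y$ is a $G$-invariant orientation of $TY\oplus E$. An *$E$-spin structure* is a spin structure on $TY\oplus E$ together with a lift to it of the action of $G$. The term *$E$-structure* refers to either notion.

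The structure group in the spin case is the inverse image of $\mathrm S(\mathrm O_n\times\mathrm O(E))$ in the spin group. It is a twisted product of two pin groups, and it takes the place of the Lipschitz group of [FT]. The manifold of Example 2 has an $\varepsilon$-orientation.

**Example 3.** Let $K=\langle\sigma,\tau\rangle\cong\mathbb Z_2^2$ act on the unit circle by $\sigma z=\bar z$ and $\tau z=-z$. Let $L$ be the real line on which $\sigma$ acts by $-1$ and $\tau$ acts trivially. Then
$$
T\mathbb S_1\oplus3L=\mathbb S_1\times4L .
$$
The element $e_1e_2e_3e_4\in\mathrm{Spin}_4$ lifts $\sigma$ and has square 1. We use it, and the trivial lift of $\tau$, to give $\mathbb S_1$ a $3L$-spin structure. The underlying spin structure is the one with constant spinors.

Twisted structures pass to boundaries and products. They can also be untwisted. Suppose that $\Pi\subset G$ acts freely on $Y$, and that $E$ is given a $\Pi$-invariant orientation, or a lift $\Pi\to\mathrm{Spin}(E)$. On $Y/\Pi$, both the descended bundle $TY\oplus E$ and the descended bundle $E$ are then oriented, or spin. Hence so is $Y/\Pi$.

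**Definition 3.** For closed $G$-manifolds, write $Y\rightsquigarrow Y'$ if there is a $G$-cobordism $W$ from $Y$ to $Y'$ such that every element with a fixed point in $W$ has one in $Y$. If $Y$ is given an $E$-structure, we also require that it extend over $W$.

This relation is transitive. Moreover, $Y\rightsquigarrow Y'$ implies $Y\times\mathbb S_1\rightsquigarrow Y'\times\mathbb S_1$ for the group $G\times K$ and the representation $E\oplus3L$.

## 4. Hyperbolic models of bundles over flat manifolds

The first proposition is an equivariant form of the embedding theorem of [KRS].

**Proposition 1.** *Let $Y$ be an admissible $G$-manifold. Let $\sigma$ act on the collar $C=Y\times[-\delta,\delta]$ by $t\mapsto-t$, and suppose, optionally, that $C$ is given an $E'$-structure. There is an admissible $(G\times\langle\sigma\rangle)$-manifold $M$, of one dimension more than $Y$, such that*

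(i) *$C$ embeds equivariantly in $M$;*

(ii) *if $g\in G$ has no fixed point in $Y$, then neither $g$ nor $g\sigma$ has one in $M$;*

(iii) *the $E'$-structure extends over $M$.*

*Proof.* We may assume $Y=Y(\Gamma,\kappa)$. Put $\Gamma_0=\ker\kappa$ and $\Gamma^+=\Gamma\times\langle\rho\rangle$. Extend $\kappa$ to $\kappa^+:\Gamma^+\to G\times\langle\sigma\rangle$ by $\rho\mapsto\sigma$. The following hold for small $\Delta$:

(a) $\Delta$ preserves orientation, and $\Delta\cap\Gamma^+\subset\Gamma_0$;

(b) $\Delta\Theta$ is torsion-free whenever $\Theta$ is torsion-free and $\Gamma_0\subset\Theta\subset\Gamma^+$;

(c) if $\lambda\in\Delta\Gamma^+$ and $\lambda\mathbb H^n$ meets $\mathbb H^n$, then $\lambda\in\Gamma^+$.

Condition (a) follows from the separability of $\Gamma_0$. Condition (b) follows from Lemma 1, since there are finitely many such $\Theta$. For (c), note that $\Gamma^+$ acts cocompactly on $\mathbb H^n$. The elements $\lambda\in\Lambda_{n+1}$ with $\lambda\mathbb H^n\cap\mathbb H^n\ne\emptyset$ therefore form finitely many double cosets of $\Gamma^+$. By separability, $\Delta\Gamma^+$ avoids the non-trivial ones.

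Put $\Gamma'=\Delta\Gamma^+$. By (a), $\kappa^+$ extends to a homomorphism $\kappa'$ on $\Gamma'$ that is trivial on $\Delta$. Its kernel $\Delta\Gamma_0$ is torsion-free by (b). Define $M=Y(\Gamma',\kappa')$.

By (c), the image of $(G\times\langle\sigma\rangle)\times\mathbb H^n$ in $M$ is an embedded copy of $Y$. A thin neighbourhood of it is equivariantly diffeomorphic to $C$. This proves (i).

If $g$ has no fixed point in $Y$, then the inverse images of $\langle g\rangle$ and $\langle g\sigma\rangle$ under $\kappa^+$ are torsion-free. By (b), so are their inverse images under $\kappa'$. This proves (ii).

An $E'$-structure on $C$ determines a $\Gamma^+$-invariant structure on $T\mathbb H^{n+1}\oplus E'$. To prove (iii), we must make it $\Gamma'$-invariant. For orientations this follows from (a). In the spin case, let $\ell$ be the given lift of the action of $\Gamma^+$.

Let $\widetilde\Lambda$ be the inverse image in $\mathrm{Spin}(n+1,1)$ of the orientation-preserving subgroup of $\Lambda_{n+1}$. It acts on the spin structure of $T\mathbb H^{n+1}\oplus E'$, trivially on $E'$, and it is normalized by $\ell(\Gamma^+)$. It is finitely generated and linear, hence residually finite. So it has a characteristic subgroup of finite index not containing $-1$. For small $\Delta$, this subgroup provides a lift $\ell'$ of $\Delta$ with
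$$
\ell(\gamma)\,\ell'(\lambda)\,\ell(\gamma)^{-1}=\ell'(\gamma\lambda\gamma^{-1}),\qquad \gamma\in\Gamma^+,\ \lambda\in\Delta .
$$
The lifts $\ell$ and $\ell'$ agree on a subgroup of index at most two in $\Delta\cap\Gamma^+$. By (A), we can shrink $\Delta$ so that they agree on the whole intersection. Then $\lambda\gamma\mapsto\ell'(\lambda)\ell(\gamma)$ is a lift of $\Gamma'$ extending $\ell$. $\square$

**Proposition 2.** *If $Y$ is an admissible $G$-manifold, then $Y\times\mathbb S_1\rightsquigarrow N$ for some admissible $(G\times K)$-manifold $N$. This remains true when $Y\times\mathbb S_1$ is given an $E'$-structure.*

*Proof.* Identify $C$ with a neighbourhood of $Y\times\{1\}$ by $(y,t)\mapsto(y,e^{it})$. Let $M$ be given by Proposition 1. The induced $(G\times K)$-manifold $M\times\langle\tau\rangle$ is admissible. Both it and $Y\times\mathbb S_1$ contain $C\times\langle\tau\rangle$, with the same action and the same $E'$-structure. Form
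$$
W=(Y\times\mathbb S_1\times[0,1])\ \cup\ (M\times\langle\tau\rangle\times[1,2])
$$
by gluing along $C\times\langle\tau\rangle\times\{1\}$ and rounding the corners. This is the usual cobordism of cutting and pasting [KKNO]. The action and the $E'$-structure extend over it, and
$$
\partial W=(Y\times\mathbb S_1)\sqcup(M\times\langle\tau\rangle)\sqcup\widehat M .
$$

The manifold $\widehat M$ is obtained by cutting two copies of $M$ along $Y$ and joining them crosswise. It is thus an equivariant double covering of $M$, with deck transformation $\tau$. Over a piece $Y(\Gamma',\kappa')$ of $M$, such a covering has the form $Y(\Gamma',\kappa'')$, where $\kappa'':\Gamma'\to G\times K$ lifts $\kappa'$. Hence $N=(M\times\langle\tau\rangle)\sqcup\widehat M$ is admissible.

An element with a fixed point in $M\times\langle\tau\rangle$ has the form $g$ or $g\sigma$. By (ii), $g$ then fixes some $y\in Y$. The element therefore fixes $(y,1)\in Y\times\mathbb S_1$. $\square$

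Let $K^k$, with generators $\sigma_j,\tau_j$, act on the torus $\mathbb T^k=(\mathbb S_1)^k$. Put $V=L_1\oplus\dots\oplus L_k$, so that $T\mathbb T^k=\mathbb T^k\times V$.

**Theorem 1.** *Let $Y$ be an admissible $G$-manifold. Let $\Pi\subset G\times K^k$ be generated by elements*
$$
\pi_j=g_j\nu_j\tau_j,\qquad g_j\in G,\quad \nu_j\in\langle\sigma_1,\dots,\sigma_{j-1}\rangle,\quad 1\le j\le k. \tag{1}
$$
*Then $X=(Y\times\mathbb T^k)/\Pi$ is a manifold, and it is cobordant to a disjoint union of closed hyperbolic manifolds.*

*Suppose, moreover, that $Y$ has an $E$-orientation (resp., an $E$-spin structure), and that $E\oplus3V$ is given a $\Pi$-invariant orientation (resp., spin structure). Then the resulting orientation (resp., spin structure) of $X$ extends over such a cobordism.*

*Proof.* Consider a non-empty product of distinct $\pi_j$, and let $j$ be its largest index. It acts on the $j$th circle by $z\mapsto-z$. Hence $\Pi$ acts freely on $\mathbb T^k$.

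Applying Proposition 2 repeatedly gives $Y\times\mathbb T^k\rightsquigarrow N$, with $N$ admissible. In the twisted case, the $(E\oplus3V)$-structure extends over the cobordism $W$. By Definition 3, $\Pi$ acts freely on $W$. Thus $W/\Pi$ is a cobordism from $X$ to the hyperbolic manifold $N/\Pi$. It is oriented, or spin, by the untwisting described in Section 3.2. $\square$

Consequently, an additive cobordism invariant that is non-zero on $X$ is non-zero on some closed *connected* hyperbolic manifold.

## 5. Harmonic spinors

A binary code is *doubly even* if the weight of each of its words is divisible by four. Such codes give abelian subgroups of spin groups [W].

**Theorem 2.** *For every $n\equiv1,2\bmod 8$ there is a closed connected hyperbolic spin $n$-manifold with $\alpha\ne0$. It is not a spin boundary, and every Riemannian metric on it has harmonic spinors.*

*Proof.* Write $n=8m+1$ or $n=8m+2$. Let $\mathcal C\subset\mathbb Z_2^n$ be the sum of $m$ copies of the extended Hamming code of length 8, supported on the first $8m$ coordinates. It is doubly even, of dimension $4m$. Identify its words with products of the reflections $\sigma_i$.

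Choose a basis of $\mathcal C$ whose words have distinct last non-zero coordinates. If a basis word ends at the coordinate $j-1$, call it $\nu_j$; note that $j\le n$. Put $\nu_j=1$ for all other $j$. Take $Y$ to be a point and $k=n$ in (1). Then $X=\mathbb T^n/\Pi$ is a flat manifold with holonomy group $\mathcal C$.

A word with support $i_1<\dots<i_{4r}$ lifts to $e_{i_1}\cdots e_{i_{4r}}\in\mathrm{Spin}(V)$, and this element has square 1. The supports of two words have an even intersection, so their lifts commute. Lifting the basis thus defines a homomorphism
$$
\Pi\to\mathcal C\to\mathrm{Spin}(V),
$$
and hence a spin structure on $X$.

This spin structure is one of those covered by Theorem 1. Indeed, $\Pi$ lifts to $\mathrm{Spin}(3V)$, because it lifts to $\mathrm{Spin}(V)$. The lift to $\mathrm{Spin}(4V)$ fixed by Example 3 matches lifts to $\mathrm{Spin}(3V)$ with lifts to $\mathrm{Spin}(V)$. This matching is a bijection, since both sets are torsors over $\mathrm{Hom}(\Pi,\pm1)$.

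Harmonic spinors on a closed flat manifold are parallel. So $\ker D$ is the subspace fixed by $\mathcal C$ in the space of spinors, which has dimension $2^{\lfloor n/2\rfloor}$. A product of $4r$ distinct generators, with $0<4r<n$, has trace zero on that space. Averaging over $\mathcal C$ gives
$$
\dim\ker D=2^{\lfloor n/2\rfloor-4m}.
$$
This equals 1 for $n=8m+1$ and 2 for $n=8m+2$. In both cases $\alpha(X)\ne0$, and Theorem 1 completes the proof. $\square$

## 6. Stiefel–Whitney numbers

Let $B_p$ be the quotient of $\mathbb T^p$ by the group generated by
$$
\tau_1,\quad \sigma_1\tau_2,\ \dots,\ \sigma_{p-1}\tau_p ,
$$
and let $B_0$ be a point. This is a real Bott manifold [KM]. Let $t_1,\dots,t_p\in H^1(B_p)$ be dual to these generators, and put $t_{p+1}=0$.

The real and imaginary parts of the coordinate $z_i$ are sections of line bundles with classes $t_i$ and $t_i+t_{i+1}$. They have no common zero, and the real parts of all the $z_i$ vanish together at exactly one point, transversally. Hence
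$$
t_i^2=t_it_{i+1},\qquad \langle t_1\cdots t_p,[B_p]\rangle=1 .
$$
The tangent bundle is a sum of line bundles with classes $t_2,\dots,t_{p+1}$. Put $x=t_1$ and $c=w_1(B_p)=t_2+\dots+t_p$.

**Lemma 2.** *One has $\langle x^p,[B_p]\rangle=1$. If $j<p$ is even, then $x^jc^{p-j}=0$. If $p$ and $j\le p$ are odd, then $\langle x^jc^{p-j},[B_p]\rangle=1$.*

*Proof.* The relations give $t_1\cdots t_j\,t_i=t_1\cdots t_{j+1}$ for $i\le j+1$. Therefore
$$
x^j=t_1\cdots t_j,\qquad x^jc=x^j(jt_{j+1}+t_{j+2}+\dots+t_p).
$$
The classes $t_{j+1},\dots,t_p$ come from $B_m$, where $m=p-j$. It follows that
$$
\langle x^jc^{m},[B_p]\rangle=\langle(jx+c)^m,[B_m]\rangle .
$$
For $m\ge1$, the class $c$ on $B_m$ comes from $B_{m-1}$, so $c^m=0$. This settles the case of even $j$. If $j$ is odd and $m$ is even, then $(x+c)^m$ contains only even powers of $x$. By the case just settled, only $x^m$ contributes. $\square$

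We apply Theorem 1 with $\mathbb T^k/\Pi=B=B_p\times B_q$. Let $x$ and $y$ denote the classes $t_1$ of the two factors. The manifold $X$ is a bundle over $B$ with fibre $Y$. Each character of $G$ determines a class in $H^1(B)$. By choosing the $g_j$ in (1), we can assign arbitrary linear combinations of the classes $t_i$ of the two factors to a basis of characters.

Suppose that $G$ has finitely many fixed points in $Y$, and let $f$ be a symmetric polynomial in the Stiefel–Whitney roots of the vertical tangent bundle. By the localization formula [KS], its integral along the fibre is
$$
\sum_{\text{fixed points}}\frac{f(\chi_1,\dots,\chi_d)}{\chi_1\cdots\chi_d}, \tag{2}
$$
where the $\chi_i$ are the weights. This sum is a polynomial in the characters, and it is to be evaluated on the corresponding classes of $B$. The first computation below parallels Stong's construction of cobordism generators from projective bundles [S].

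**Theorem 3.** *For every $n\ge4$ there is a closed connected hyperbolic $n$-manifold that is not a boundary. If $n+1$ is not a power of two, it can be chosen with $s_n\ne0$. The ring $\mathfrak N_*$ is generated by closed hyperbolic manifolds.*

*Proof.* Let $Y$ be the surface of Example 1, let $p+q=n-2$, and assign $x,y$ to $u,v$. By (2), the fibre integral of the vertical class $s_m$ is
$$
S_m=\frac{u^m+v^m}{uv}+\frac{u^m+w^m}{uw}+\frac{v^m+w^m}{vw}=\frac{u^{m+1}+v^{m+1}+w^{m+1}}{uvw}.
$$

Suppose first that $n\ge2$ and that $n+1$ is not a power of two. Then $S_n\ne0$. Choose $p$ and $q$ so that $u^pv^q$ occurs in $S_n$. Every other monomial of that degree vanishes on $B$, and $s_n(TB)=0$. Hence $s_n[X]=1$. Theorem 1 and Thom's theorem give the last two assertions.

Now let $n=2^j-1\ge7$. Put $m=n-2$, $p=n-3$ and $q=1$, so that $y^2=0$. We compute the number $s_2s_m[X]$. One has $s_m(TB)=0$ and $s_2(TB)=c^2$, where $c=w_1(B_p)$. Therefore
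$$
s_2s_m[X]=\langle c^2S_m+U,[B]\rangle,
$$
where $U$ is the fibre integral of the vertical class $s_2s_m$.

The first term is a multiple of $\langle c^2x^{p-2},[B_p]\rangle$. This vanishes by Lemma 2, since $p$ is even. For the second term, (2) and the identity $u^3+v^3+w^3=uvw$ give
$$
\begin{aligned}
U&=\frac{u^m(v^3+w^3)+v^m(u^3+w^3)+w^m(u^3+v^3)}{uvw}\\
&=u^m+v^m+w^m+\frac{u^{m+3}+v^{m+3}+w^{m+3}}{uvw}.
\end{aligned}
$$
The last fraction is zero, because $m+3=2^j$. Since $m$ is odd, the coefficient of $u^{m-1}v=u^pv$ in $U$ is 1. Thus $s_2s_m[X]=1$, and Theorem 1 applies. $\square$

**Theorem 4.** *Let $n$ be odd, and suppose that neither $n+1$ nor $n+3$ is a power of two. There is a closed connected orientable hyperbolic $n$-manifold with $s_n\neq0$. It bounds no compact manifold, orientable or not.*

*Proof.* Let $Y$ be the manifold of Example 2. The characters $u_1+u_2$, $u_1+u_3$ and $\varepsilon$ form a basis. Assign to them the classes
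$$
x,\qquad y,\qquad c=w_1(B)=c'+c'',
$$
where $c'=w_1(B_p)$ and $c''=w_1(B_q)$. Then $\Pi$ preserves the orientation of $\varepsilon\oplus3V$, so the oriented case of Theorem 1 applies. It remains to find $p$ and $q$, with $p+q=n-3$, for which $s_n[X]=1$.

By (2), the fibre integral of the vertical class $s_n$ is
$$
\sum_j\sum_{i}\frac{(u_i+u_j)^n}{\prod_{l\ne i}(u_i+u_l)} .
$$
By Lagrange interpolation, the inner sum is the complete symmetric polynomial of degree $n-3$ in the $u_i+u_j$, with $j$ fixed. The fibre integral is therefore the part of degree $n-3$ of the series
$$
S=\sum_j\prod_{i\ne j}(1+u_i+u_j)^{-1}.
$$
Put $A_1=1+x$, $A_2=1+y$, $A_3=1+x+y+c$, and $A_i'=A_i+c$. Bringing the four terms of $S$ to a common denominator gives the numerator
$$
A_1'A_2'A_3'+A_1'A_2A_3+A_1A_2'A_3+A_1A_2A_3'=c^2(A_1+A_2+A_3)+c^3=c^2 .
$$
Hence
$$
S=\frac{c^2}{P_1P_2P_3},\qquad P_i=A_iA_i' .
$$

Take $p$ and $q$ odd. By Lemma 2, evaluation on $[B]$ can be carried out in three steps:

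1. keep the monomials that are odd in $x$ and $y$, and even in $c'$ and $c''$;
2. substitute $x=c'=\xi$ and $y=c''=\eta$;
3. take the coefficient of $\xi^p\eta^q$.

The part of $S$ that is odd in $x$ and $y$ is $xy\,\partial_x\partial_yS$. One has
$$
\partial_xP_1=\partial_xP_3=\partial_yP_2=\partial_yP_3=c,\qquad \partial_yP_1=\partial_xP_2=0,
$$
and $P_1+P_2+P_3=1+c$. It follows that
$$
xy\,\partial_x\partial_yS=\frac{xy\,c^4(1+c)}{(P_1P_2P_3)^2}.
$$
The first step replaces the factor $1+c$ by 1. After the second step, $P_1=P_2=(1+\xi)(1+\eta)$ and $P_3=1+\xi+\eta$. The resulting series is
$$
\xi\eta\,(1+\xi+\eta)^2\,\Phi^4,\qquad \Phi=\frac{\xi+\eta}{(1+\xi)(1+\eta)(1+\xi+\eta)} . \tag{3}
$$
All its monomials are odd in both variables. Its part of degree $n-3$ is non-zero if, and only if, $\Phi$ has a non-zero part $\Phi_l$ of degree $l=\lfloor(n-5)/4\rfloor$.

The identity
$$
\xi\eta\,\Phi=1+\frac1{1+\xi}+\frac1{1+\eta}+\frac1{1+\xi+\eta}
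$$
shows that
$$
\xi\eta\,\Phi_l=\xi^{l+2}+\eta^{l+2}+(\xi+\eta)^{l+2}.
$$
This vanishes exactly when $l+2=\lfloor(n+3)/4\rfloor$ is a power of two, that is, when $n+1$ or $n+3$ is a power of two. Under the hypothesis of the theorem, some monomial $\xi^p\eta^q$ of degree $n-3$ thus occurs in (3). For these $p$ and $q$, one has $s_n[X]=1$. $\square$

**Remark.** Theorem 4 leaves undecided the existence of orientable examples in even dimensions and in the odd dimensions it excludes, the first of which is $n=5$. Nor do we determine which classes of $\mathfrak N_n$ contain a hyperbolic manifold.

**Example 4.** The group $\mathfrak N_7$ has two elements. Theorem 3 represents the non-zero one by a hyperbolic manifold. Its model $X$ is a bundle over $B_4\times\mathbb S_1$, and its fibre is the surface made of four right-angled pentagons.

**Example 5.** For $n=9$, the part of degree 6 of (3) is $\xi^5\eta+\xi\eta^5$. A bundle over $B_5\times\mathbb S_1$, with fibre made of eight right-angled dodecahedra, therefore yields an orientable hyperbolic 9-manifold that does not bound. In the same dimension, Theorem 2 yields a hyperbolic spin manifold with $\alpha\neq0$. Its model is a flat manifold whose holonomy group is the extended Hamming code.
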